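\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Span}{span}

\begin{document}
\title[Classification of Holomorphic Mappings of Hyperquadrics]{Classification of Holomorphic Mappings of Hyperquadrics\\ from $\C^n$ to $\C^N$ for $N\le n^2/4+2n-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

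\begin{abstract}
We classify the holomorphic mappings between Levi-nondegenerate hyperquadrics of arbitrary signatures in $\C^n$ and $\C^N$ for $N\le n^2/4+2n-2$. The case $n=2$ is the theorem of Faran, Lebl and Reiter. For $n\ge3$, once cancelling components are removed, every mapping either has degree at most two or is a projected tensor product of the identity with at most $n/2+1$ functions. The range is optimal for every $n$ and every source hyperquadric. We obtain an explicit list of families for $N\le4n-6$, and a finite list of mappings for $N\le2n-1$. The proof rests on a sharp estimate for the rank of the multiplier of a mapping, valid in every codimension.
\end{abstract}

\maketitle

\section{Introduction and Results}

By the work of Poincar\'e \cite{Po} and Alexander \cite{Al}, a non-constant holomorphic mapping between open pieces of the sphere in $\C^n$, $n\ge2$, is linear fractional. New mappings appear when the dimension of the target grows, and still more when spheres are replaced by hyperquadrics.

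A \emph{Hermitian space} is a finite-dimensional complex vector space with a nondegenerate Hermitian form, always written $\la\cdot,\cdot\ra$. A \emph{similarity} is a linear isomorphism of Hermitian spaces which multiplies the form by a nonzero real number. Let $V$ be a Hermitian space of dimension $n+1\ge3$ and signature $(\mu,\nu)$, where $\mu\ge\nu\ge1$. Its \emph{hyperquadric} is
\[
Q=\{[Z]\in\PP(V)=\PP^n:\la Z,Z\ra=0\}.
\]
In a suitable chart $\C^n$ it is given by $\sum_{j\le\mu}|z_j|^2-\sum_{j>\mu}|z_j|^2=1$, so it is the sphere if $\nu=1$. Let $Q'\subset\PP(V')=\PP^N$ be a second hyperquadric. By a \emph{mapping from $Q$ to $Q'$} we mean $H=[F]$, where $F\not\equiv0$ is a $V'$-valued holomorphic function near a point of $Q$ with $\la F,F\ra=0$ on $Q$. We identify a mapping with its continuations along $Q$. Two mappings are \emph{equivalent} if $\widetilde H\circ\sigma=\sigma'\circ H$ for some similarities $\sigma,\sigma'$.

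Non-constant mappings of spheres are linear for $N\le2n-2$ by Webster \cite{We} and Faran \cite{F2}. Huang--Ji \cite{HJ} classified them for $N=2n-1$, $n\ge3$. For $n\ge4$ the classification was extended to $N=2n$ by Hamada \cite{Ha}, to $N\le3n-4$ by Huang--Ji--Xu \cite{HJX} and to $N=3n-3$ by Andrews--Huang--Ji--Yin \cite{AHJY}. Al Helal \cite{AH} recently settled $(n,N)=(3,6)$. For larger $N$ there are sharp degree bounds, due to Ji--Yin \cite{JY} for $N\le4n-6$, $n\ge7$, and to Chen--Gao--Yin--Yuan \cite{CGYY} for $N<n^2+\binom{n-2}2$, $n\ge3$.

For arbitrary signatures one has the rigidity theorems of Baouendi--Ebenfelt--Huang \cite{BEH} and Gao--Ng \cite{GN2}, the latter covering $N\le2n-2$, and the gap theorem of Gao--Ng \cite{GN3}. The case $(n,N)=(2,3)$ was solved by Faran \cite{F1} for the sphere and by Lebl \cite{Le} for the other target. Reiter \cite{Re} proved both results by a single method.

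\begin{theorem}[{\cite{F1}, \cite{Le}, \cite[Theorem 1.3]{Re}}]\label{thm:FLR}
Let $n=2$ and $N=3$. A mapping from $Q$ to $Q'$ whose image is not contained in $Q'$ is equivalent to a linear embedding, to one of six rational maps of degree two, or to one of the cubic maps
\begin{equation}\label{eq:cubic}
\bigl(z^3,\sqrt3\,zw,w^3\bigr),\qquad \frac{\bigl(2w^3,\;z(z^2+3),\;\sqrt3\,w(z^2-1)\bigr)}{3z^2+1}.
\end{equation}
\end{theorem}

We show that this is the first case of a classification valid in all dimensions and signatures. To state it we need two constructions.

First, we call $[F]$ \emph{reduced} if the values of $F$ span $V'$. In suitable orthonormal coordinates every mapping has the form $[F_1:\psi:\psi:0]$, where $[F_1]$ is reduced, $\psi$ is an arbitrary tuple of holomorphic functions, and the two copies of $\psi$ carry opposite signs (Lemma \ref{lem:red}). We call $[F_1]$ the \emph{reduced part}. It is absent exactly when the image lies in $Q'$.

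The second construction is a version of D'Angelo's tensor product \cite{DA}. Let $T$ be a Hermitian space of dimension $r$, and let $f=(f_1,\dots,f_r)$ be a $T$-valued holomorphic function with linearly independent components. We give $V\otimes T$ the product form and put
\[
K_f=\{\kappa\in V\otimes T:\la Z\otimes f(Z),\kappa\ra\equiv0\}.
\]
The elements of $K_f$ correspond to the \emph{linear relations} $\sum\ell_if_i\equiv0$ with $\ell_i\in V^*$. The vectors $Z\otimes f(Z)$ span $K_f^\perp$. If $\pi$ is the projection onto the Hermitian space $K_f^\perp/(K_f\cap K_f^\perp)$, then
\[
H_f(Z)=\bigl[\pi\bigl(Z\otimes f(Z)\bigr)\bigr]
\]
is a reduced mapping from $Q$ to a hyperquadric in a projective space of dimension
\begin{equation}\label{eq:N}
N_f=r(n+1)-1-\dim K_f-\dim(K_f\cap K_f^\perp).
\end{equation}
We can now state the classification.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $N\le n^2/4+2n-2$. Let $Q\subset\PP^n$ and $Q'\subset\PP^N$ be hyperquadrics of arbitrary signatures, and let $H$ be a mapping from $Q$ to $Q'$ whose image is not contained in $Q'$. Then the reduced part of $H$ is equivalent to a mapping of exactly one of the following types:
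\begin{itemize}
\item[(i)] $H_f$ with $f:V\to T$ linear. These are the reduced rational mappings of degree at most two.
\item[(ii)] $H_f$ with $[f]$ not linear and $2\le r\le n/2+1$.
\item[(iii)] For $n=2$ only, one of the two maps \eqref{eq:cubic}.
\end{itemize}
Two mappings $H_f$ and $H_{\tilde f}$ are equivalent if and only if $[\tilde f\circ\sigma]=[\tau\circ f]$ for some similarities $\sigma$ and $\tau$.

The range is optimal: for every $n\ge2$ and every $Q$ there is a reduced cubic mapping with $N=\lfloor n^2/4\rfloor+2n-1$ which is of none of these types.
\end{theorem}

A mapping of type (ii) is written down by choosing its linear relations and solving them by Cramer's rule (Remark \ref{rem:cramer}). It is linear fractional on each fibre of $[f]$, and these fibres have dimension at least $n/2$; compare Huang's partial linearity theorem for spheres \cite{Hu}. In the lower part of the range the list reads as follows.

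\begin{theorem}\label{thm:list}
Let $n\ge3$ and $N\le4n-6$. Every reduced mapping from $Q\subset\PP^n$ to $Q'\subset\PP^N$ is equivalent to $H_f$ with $f$ in exactly one of the following families:
\[
\begin{array}{clcl}
&f&\dim K_f&N\\ \hline
\mathrm{(i)}&\text{linear}&\binom r2&\text{see Proposition \ref{prop:quad}}\\
\mathrm{(ii)}&(1,\varphi)&0&2n+1\\
\mathrm{(iii)}&(\ell_1,\ell_2,\ell_3)\times(\ell_4,\ell_5,\ell_6)&2&3n-2,\ 3n-1\text{ or }3n\\
\mathrm{(iv)}&(\ell_3,\ \ell_3\varphi,\ -\ell_1-\ell_2\varphi)&1&3n\text{ or }3n+1\\
\mathrm{(v)}&(1,\varphi,\chi)&0&3n+2
\end{array}
\]
The form on $T$ is arbitrary, the $\ell_i$ are linear forms and $\varphi,\chi$ are holomorphic functions. In {\rm(iii)} the three components of the cross product have no common factor. In {\rm(ii)}, {\rm(iv)} and {\rm(v)} the only conditions are that the components of $f$ are independent and that $\dim K_f$ is as stated.
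\end{theorem}

In particular, for $n\ge3$ and $N\le2n$ all reduced mappings have degree at most two. For $N\le2n-1$ there is a finite list, as in Theorem \ref{thm:FLR}.

\begin{corollary}\label{cor:finite}
Let $n\ge3$ and $N\le2n-1$. A nonlinear reduced mapping has $N=2n-1$ and is equivalent to one of the following:
\begin{itemize}
\item[(a)] $H_f$ with $f(Z)=(\la Z,\alpha\ra,\la Z,\beta\ra)$, where $T=\C^2$ has the form $|\cdot|^2+\varepsilon|\cdot|^2$, $\varepsilon=\pm1$, and $\alpha,\beta\in V$ are independent with $\la\alpha,\alpha\ra+\varepsilon\la\beta,\beta\ra=0$.
\item[(b)] For $n=3$ only, $H_f$ with $f(Z)=Z$, where $T$ is $V$ with the form $\la BZ,W\ra$, and $B$ is self-adjoint and diagonalizable with eigenvalues $\lambda,\lambda,-\lambda,-\lambda$, $\lambda\in\{1,i\}$.
\end{itemize}
Type {\rm(a)} consists of four equivalence classes if $\nu=1$, of eight if $\mu>\nu>1$, and of six if $\mu=\nu$. Type {\rm(b)} consists of one class if $\nu=1$ and of three if $\nu=2$.
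\end{corollary}

We now describe the proof. Each mapping satisfies an identity $\la F(Z),F(W)\ra=\la Z,W\ra A(Z,W)$. Following Gao--Ng \cite{GN1} we call $A$ the \emph{multiplier}. Its rank as a Hermitian kernel, which a priori may be infinite, will be called the \emph{rank} of the mapping. It should not be confused with Huang's geometric rank. By linear algebra, the reduced mappings of finite rank $r$ are the $H_f$ with $\dim T=r$. The main step is therefore to bound the rank.

\begin{theorem}\label{thm:rank}
Let $n\ge3$, let $N$ be arbitrary, and let $H$ be a reduced mapping from $Q\subset\PP^n$ to $Q'\subset\PP^N$ of rank at least $k$.
\begin{itemize}
\item[(i)] If $1\le k\le(n+3)/2$, then $N\ge k(n+2-k)-1$.
\item[(ii)] If $3\le k\le(n+4)/2$ and $H$ is not a rational map of degree at most two, then
\[
N\ge k(n+4-k)-5.
\]
For all such $n$ and $k$, equality occurs for a suitable $Q$.
\end{itemize}
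\end{theorem}

The numbers in (i) are the thresholds in the gap theorem of \cite{GN3}. It is (ii) that gives the optimal range. For $n=2$ and $k=3$ it fails because of the maps \eqref{eq:cubic}, and in that dimension we quote Theorem \ref{thm:FLR}. The case $(n,N)=(2,4)$ lies just outside our range and is not treated here.

To prove Theorem \ref{thm:rank} we restrict $H$ to the members of a generic flag, and compare the growth of the span of its components with the rank of $A$ on the orthogonal flag. Restriction to linear subspaces, combined with orthogonality, is the method of Faran \cite{F2} and Gao--Ng \cite{GN2,GN3}; see also \cite{AH}. Lemma \ref{lem:thick} is a known argument with a moving hyperplane, see \cite[Lemma 2.3]{CGYY} and \cite[Lemma 2.2]{HSY}. The encoding of mappings by Hermitian forms, and of quadratic mappings by pairs of forms, is due to D'Angelo \cite{DA} and Lebl \cite{Le}. The new ingredients are Lemmas \ref{lem:thin} and \ref{lem:jump}, which recover the multiplier from the flag.

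Section \ref{sec:prelim} contains the setup and a restriction lemma, and Section \ref{sec:normal} the normal form $H_f$. The rank is estimated in Section \ref{sec:rank}. The examples of Section \ref{sec:ex} show that the estimate is sharp. Section \ref{sec:proof} completes the classification.

\section{Preliminaries}\label{sec:prelim}

\subsection{Setup}
We write $m=n+1=\dim V$. Let $H=[F]$ be defined near $[p]\in Q$. We choose an affine hyperplane of $V$ which contains $p$ but not $0$, and regard $F$ as a function on a small ball $\Omega$ about $p$ in this hyperplane. The function $\la F(Z),F(W)\ra$ is holomorphic in $(Z,\overline W)$. By complexification it vanishes near $(p,p)$ on the smooth hypersurface $\la Z,W\ra=0$. After shrinking $\Omega$ we therefore have
\begin{equation}\label{eq:map}
\la F(Z),F(W)\ra=\la Z,W\ra\,A(Z,W),\qquad Z,W\in\Omega,
\end{equation}
where $A$ is holomorphic in $(Z,\overline W)$ and $A(W,Z)=\overline{A(Z,W)}$. We put
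\[
\cU=\Span\{\la F(\cdot),F(W)\ra:W\in\Omega\},\qquad
\cA=\Span\{A(\cdot,W):W\in\Omega\}.
\]
The rank of $H$ is $\dim\cA$. By the identity theorem it does not change when $\Omega$ is shrunk. Another choice of $F$ multiplies $\cA$ by a meromorphic function, so the rank is invariant under equivalence. If $H$ is reduced, then $\cU$ is the span of the components of $F$, so $\dim\cU=N+1$ and $A\not\equiv0$.

\begin{lemma}\label{lem:red}
\begin{itemize}
\item[(i)] In suitable orthonormal coordinates $F=(F_1,\psi,\psi,0)$, where the components of $F_1$ are independent and the two copies of $\psi$ carry opposite signs. Some blocks may be absent.
\item[(ii)] Let $G,\widetilde G$ be functions on the same set whose values span two Hermitian spaces. If $\la\widetilde G(Z),\widetilde G(W)\ra=c\la G(Z),G(W)\ra$ for a real constant $c\ne0$, then $\widetilde G=\tau\circ G$ for a similarity $\tau$.
\end{itemize}
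\end{lemma}

\begin{proof}
(i) Let $E$ be the span of $F(\Omega)$, and write $E=E_1\oplus E_0$ with $E_0=E\cap E^\perp$. Then $E_1$ is nondegenerate and $E_0$ is a totally isotropic subspace of $E_1^\perp$. Hence $E_1^\perp$ has an orthonormal basis in which $E_0$ is spanned by vectors $e_i^++e_i^-$ with $\la e_i^\pm,e_i^\pm\ra=\pm1$. Let $F_1$ be the $E_1$-component of $F$.

(ii) A combination $\sum\gamma_iG(Z_i)$ vanishes if and only if it is orthogonal to all $G(W)$, and likewise for $\widetilde G$. So $G(Z)\mapsto\widetilde G(Z)$ extends to a linear isomorphism, which multiplies the form by $c$.
\end{proof}

By (ii), the reduced part of a mapping is well defined up to equivalence.

\subsection{Restriction to Linear Subspaces}
Let $\cB\ne0$ be a finite-dimensional space of holomorphic functions on $\Omega$. If a linear subspace $\Lambda\subset V$ meets $\Omega$, we write $\cB|_\Lambda$ for the space of restrictions to the convex set $\Lambda\cap\Omega$. Let $t_a(\cB)$ be the maximum of $\dim\cB|_\Lambda$ over all such $\Lambda$ of dimension $a$. These subspaces form a connected manifold, and $\dim\cB|_\Lambda$ is locally the rank of a matrix of Taylor coefficients depending holomorphically on $\Lambda$. So the maximum is attained on a dense open set.

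The second part of the next lemma is a local form of the fundamental theorem of projective geometry.

\begin{lemma}\label{lem:restr}
\begin{itemize}
\item[(i)] We have $t_1(\cB)=1$ and $t_{a+1}(\cB)\ge\min(t_a(\cB)+1,\dim\cB)$ for $1\le a<m$.
\item[(ii)] If $t_2(\cB)\le2$ and $\dim\cB\ge3$, then $\cB=\varphi L$ for a holomorphic function $\varphi$ on $\Omega$ and a subspace $L\subset V^*$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Clearly $t_1=1$ and $t_{a+1}\ge t_a$. Suppose $t_{a+1}=t_a$, and let $\Lambda$ attain $t_a$. An element of $\cB$ vanishing on $\Lambda$ then vanishes on each $(a+1)$-dimensional subspace containing $\Lambda$, hence on $\Omega$. Thus $t_a=\dim\cB$.

(ii) Choose $b_0,b_1\in\cB$ and $o\in\Omega$ such that $b_0$ and $d(b_1/b_0)$ do not vanish at $o$. On a generic line through $o$, the restrictions of $b_0,b_1$ have independent $1$-jets at $o$ and span the restriction of $\cB$. So no nonzero element of $\cB$ vanishes to second order at $o$. Hence there are affine coordinates $z$ centred at $o$ and a basis $b_0,\dots,b_s$ of $\cB$, with $s\ge2$, such that $g_i=b_i/b_0=z_i+O(|z|^2)$ for $1\le i\le s$.

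On each line through $o$ the $g_i$ span a space of dimension at most one. This gives $z_jg_i=z_ig_j$. Hence $b_i=z_i\varphi$ for $i\ge1$, where $\varphi$ is holomorphic on $\Omega$ and $\varphi(o)\ne0$. On a generic line near $o$ the functions $z_1,z_2$ are independent, so $b_0/\varphi$ is a linear combination of them there. Thus all second directional derivatives of $b_0/\varphi$ vanish, and $b_0/\varphi$ is affine. Affine functions on $\Omega$ are restrictions of elements of $V^*$.
\end{proof}

The Hermitian form plays no role in this lemma, so it also applies with $V$ replaced by a subspace meeting $\Omega$.

\section{Normal Form for Mappings of Finite Rank}\label{sec:normal}

\begin{proposition}\label{prop:normal}
A reduced mapping has finite rank $r$ if and only if it is equivalent to some $H_f$ with $\dim T=r$. In this case the components of $f$ can be taken to be any basis of $\cA$. The mappings $H_f$ and $H_{\tilde f}$ are equivalent if and only if $[\tilde f\circ\sigma]=[\tau\circ f]$ for some similarities $\sigma,\tau$.
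\end{proposition}

\begin{proof}
The multiplier of $H_f$ is $\la f(Z),f(W)\ra$, which has rank $\dim T$. Conversely, let $f_1,\dots,f_r$ be a basis of $\cA$. By Hermitian symmetry, $A(Z,W)=\sum h_{ij}f_i(Z)\overline{f_j(W)}$ with an invertible Hermitian matrix $(h_{ij})$. This matrix makes $T=\C^r$ a Hermitian space. By \eqref{eq:map} and Lemma \ref{lem:red}(ii), $F$ and $\pi(Z\otimes f)$ differ by a similarity.

By \eqref{eq:map}, each of $[f]$ and $H_f$ is a rational expression in $Z$ and the other, so they continue together along $Q$. By Lemma \ref{lem:red}(ii), a similarity $\sigma'$ with $H_{\tilde f}\circ\sigma=\sigma'\circ H_f$ exists if and only if
\[
\la\tilde f(\sigma Z),\tilde f(\sigma W)\ra=\pm\varphi(Z)\overline{\varphi(W)}\,\la f(Z),f(W)\ra
\]
for a meromorphic function $\varphi$. By the same lemma, this means that $\tilde f\circ\sigma=\tau\circ(\varphi f)$ for a similarity $\tau$.
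\end{proof}

For a self-adjoint operator $B\ne0$ on $V$, let $T=V/\ker B$ with the form $\la BZ,W\ra$, and let $f$ be the quotient map. We write $H_B$ for $H_f$. Every linear $f$ arises in this way. The next proposition is in substance Lebl's reduction of quadratic mappings to pairs of Hermitian forms, whose canonical forms are classical; see \cite{Le}.

\begin{proposition}\label{prop:quad}
For a reduced mapping $H$ the following are equivalent:
\begin{itemize}
\item[(a)] $H$ is rational of degree at most two.
\item[(b)] $\cA=\varphi L$ for a meromorphic function $\varphi$ and a subspace $L\subset V^*$.
\item[(c)] $H$ is equivalent to some $H_B$.
\end{itemize}
For $H_B$, the number $N+1$ is the rank of $B^{(2)}=B\otimes1+1\otimes B$ on $\operatorname{Sym}^2V$. If $B$ has rank one, then $H_B$ is equivalent to the identity. Otherwise $H_B$ and $H_{\widetilde B}$ are equivalent if and only if $\widetilde B=c\,\sigma B\sigma^{-1}$ for a real $c\ne0$ and a similarity $\sigma$.
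\end{proposition}

\begin{proof}
If (a) holds, then $F=\varphi G$ with $G$ homogeneous quadratic. The polynomial $\la G(Z),G(W)\ra$ is divisible by the irreducible polynomial $\la Z,W\ra$, and the quotient is sesquilinear. This gives (b). Proposition \ref{prop:normal} shows that (b) implies (c), and (c) clearly implies (a). The dimension formula follows from
\[
2\la Z,W\ra\la BZ,W\ra=\la B^{(2)}(Z\otimes Z),W\otimes W\ra.
\]
The remaining assertions follow from Proposition \ref{prop:normal}, because two linear maps of rank at least two which define the same projective map are proportional.
\end{proof}

\begin{remark}\label{rem:cramer}
To write down the mappings $H_f$, choose $T$ and a subspace $K\subset V\otimes T$, and consider the linear system
\begin{equation}\label{eq:system}
\la Z\otimes f,\kappa\ra=0\qquad(\kappa\in K)
\end{equation}
for $f$. Its coefficients are linear in $Z$. Let $r-s$ be its rank over the field of rational functions. By Cramer's rule its meromorphic solutions are $f=\sum_{i=1}^s\varphi_ip_i$, where the $\varphi_i$ are arbitrary and the nonzero entries of the $p_i$ are signed minors of order $r-s$. Each solution defines a mapping to the hyperquadric of $K^\perp/(K\cap K^\perp)$, unless the class of $Z\otimes f$ vanishes identically. Every $H_f$ is obtained in this way with $K=K_f$. It is thus rational if $s=1$, and otherwise it belongs to a family with $s-1$ free functions and a fixed target.

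If the form on $K$ has signature $(k_+,k_-)$ and nullity $k_0$, then the signature of the target is that of $V\otimes T$ minus $(k_++k_0,k_-+k_0)$.
\end{remark}

\section{Estimates for the Rank}\label{sec:rank}

In this section $H$ is reduced. If $\cA$ is finite-dimensional we put $\cA_0=\cA$. Otherwise we let $\cA_0$ be any subspace of $\cA$ of dimension $m+1$. We write
\[
t_a=t_a(\cA_0),\qquad a^*=m+1-a.
\]
For subspaces $\Lambda,\Lambda'$ meeting $\Omega$ we put
\[
\rk(\Lambda,\Lambda')=\dim\Span\{A(\cdot,W)|_\Lambda:W\in\Lambda'\cap\Omega\}.
\]
This is the rank of the matrix $(A(Z,W))$ with $Z\in\Lambda\cap\Omega$ and $W\in\Lambda'\cap\Omega$. Hence $\rk(\Lambda,\Lambda')=\rk(\Lambda',\Lambda)$.

Let $E$ be a subspace meeting $\Omega$, and let $\Lambda=\ker\ell$, $\ell\in E^*$, be a hyperplane in $E$. Let $\cB(\Lambda,E)$ be the space of holomorphic functions $b$ on $E\cap\Omega$ with $\ell b\in\cU|_E$. Then
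\begin{equation}\label{eq:member}
A(\cdot,W)|_E\in\cB(\Lambda,E)\qquad\text{for all }W\in\Lambda^\perp\cap\Omega.
\end{equation}
Indeed, if $W\notin E^\perp$, then $\la\cdot,W\ra|_E$ is a nonzero multiple of $\ell$, and \eqref{eq:map} applies. The other $W$ are limits of these, and $\cB(\Lambda,E)$ is finite-dimensional.

Consider the complete flags $0=\Lambda_0\subset\Lambda_1\subset\dots\subset\Lambda_m=V$ for which $\Lambda_1$ and $\Lambda_{m-1}^\perp$ meet $\Omega$. They form an open set in the flag manifold. It contains the connected set of flags with $\Lambda_1=\Lambda_{m-1}^\perp=\C p$. Let $\mathcal F$ be the component containing this set. It is preserved by the involution $(\Lambda_a)\mapsto(\Lambda_{m-a}^\perp)$.

We call a flag in $\mathcal F$ \emph{generic} if it maximizes each of the numbers
\[
\dim\cU|_{\Lambda_a},\qquad \rk(\Lambda_a,\Lambda_{a-1}^\perp),\qquad \dim\cA_0|_{\Lambda_a},\qquad\dim\cA_0|_{\Lambda_{a-1}^\perp}\qquad(1\le a\le m)
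\]
and, for $a\ge2$, the dimension of the space of $1$-jets along $\Lambda_{a-1}$ of elements of $\cU|_{\Lambda_a}$. All these numbers are bounded, the second by \eqref{eq:member}. Locally they are ranks of matrices of Taylor coefficients which depend holomorphically on the flag. Here we use that $\Lambda^\perp$ is antiholomorphic in $\Lambda$ and $A$ is antiholomorphic in $W$; for the fourth number we conjugate the matrix. So the generic flags form a dense open subset of $\mathcal F$.

For a generic flag the third and fourth numbers are $t_a$ and $t_{a^*}$, and we put
\[
\rho_a=\rk(\Lambda_a,\Lambda_{a-1}^\perp),\qquad c_a=\dim\cB(\Lambda_{a-1},\Lambda_a)=\dim\cU|_{\Lambda_a}-\dim\cU|_{\Lambda_{a-1}},
\]
where $\cU|_{\Lambda_0}=0$. Thus
\begin{equation}\label{eq:sum}
N+1=c_1+\dots+c_m.
\end{equation}
From \eqref{eq:member}, the involution of $\mathcal F$ and $A\not\equiv0$ we obtain
\begin{equation}\label{eq:sym}
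c_a\ge\rho_a=\rho_{a^*},\qquad\rho_1=1.
\end{equation}

\begin{definition}
An index $a$ with $2\le a\le m$ is \emph{thick} if, for a generic flag, some nonzero element of $\cU|_{\Lambda_a}$ vanishes to second order along $\Lambda_{a-1}$. Otherwise it is \emph{thin}.
\end{definition}

This does not depend on the generic flag. An index $a$ is thin exactly when restriction to $\Lambda_{a-1}$ is injective on $\cB(\Lambda_{a-1},\Lambda_a)$.

We need three lemmas. We state them, deduce the estimates, and prove the lemmas afterwards.

\begin{lemma}\label{lem:thin}
If $a$ is thin, then $\rho_a\ge t_{a^*}$. If in addition $a\ge3$, then $\rho_{a-1}\ge\min(t_{a^*}+1,t_{a-1})$.
\end{lemma}

\begin{lemma}\label{lem:thick}
If $a$ is thick, then $c_a\ge a$.
\end{lemma}

\begin{lemma}\label{lem:jump}
If $a\ge3$ and $c_{a-1}<c_a=a$, then $t_2\le2$.
\end{lemma}

\begin{proof}[Proof of the estimates in Theorem \ref{thm:rank}]
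We have $m\ge4$ and $\dim\cA_0\ge k$. For $1\le i\le m/2+1$ there are $m+2-2i$ indices $a$ with $\min(a,a^*)\ge i$. Therefore
\begin{equation}\label{eq:count}
\sum_{a=1}^m\min(a,a^*,j)=j(m+1-j)\qquad(1\le j\le m/2+1).
\end{equation}

(i) Lemma \ref{lem:restr}(i) gives $t_a\ge\min(a,k)$. By \eqref{eq:sym} and Lemmas \ref{lem:thin} and \ref{lem:thick}, we get $c_a\ge\min(a,a^*,k)$ for every $a$. Now apply \eqref{eq:sum} and \eqref{eq:count}.

(ii) The space $\cA_0$ is not of the form $\varphi L$. This follows from Proposition \ref{prop:quad} if $\cA_0=\cA$, and from $\dim\cA_0>m$ otherwise. So Lemma \ref{lem:restr} gives $t_2\ge3$, and then $t_b\ge d_b$ for all $b$, where
\[
d_1=1,\qquad d_b=\min(b+1,k)\quad(b\ge2).
\]
By \eqref{eq:count} with $j=k-1$,
\[
\sum_{a=1}^m d_{\min(a,a^*)}=(k-1)(m+2-k)+m-2=k(n+4-k)-4.
\]
It suffices to show that $\sum c_a$ is at least this number. We compare the two sums on the pairs $\{b,b^*\}$ with $b\le b^*$.

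For $b=1$ we have $c_1,c_m\ge1=d_1$. Let $b\ge2$. If $b$ or $b^*$ is thin, then \eqref{eq:sym} and Lemma \ref{lem:thin} give
\begin{equation}\label{eq:pair}
c_b,\ c_{b^*}\ge\min(t_b,t_{b^*})=t_b,
\end{equation}
and $t_b\ge d_b$. If both are thick and $b^*\ge b+2$, then Lemma \ref{lem:thick} gives $c_b+c_{b^*}\ge2b+2\ge2d_b$. Only the middle of the flag remains.

\emph{Case $m=2b$.} We may assume that $b$ and $b+1$ are thick, so $c_b\ge b$ and $c_{b+1}\ge b+1$. Since $t_2\ge3$, Lemma \ref{lem:jump} shows that these are not both equalities. Hence $c_b+c_{b+1}\ge2b+2\ge2d_b$.

\emph{Case $m=2b-1$.} Here $b=b^*\ge3$, and we are done if $c_b\ge d_b$. Otherwise $b$ is thick by \eqref{eq:pair}, so $c_b=b$ and $d_b=b+1$. Then $d_{b-1}=b$, and we have to make up a deficit of one. If $b+1$ were thin, Lemma \ref{lem:thin} would give
\[
c_b\ge\rho_b\ge\min(t_{b-1}+1,t_b)\ge b+1,
\]
which is false. So $b+1$ is thick, and Lemmas \ref{lem:thick} and \ref{lem:jump} give $c_{b+1}\ge b+2$. Moreover $c_{b-1}\ge b-1$, by Lemma \ref{lem:thick} if $b-1$ is thick and by \eqref{eq:pair} if it is thin. Hence $c_{b-1}+c_{b+1}\ge2b+1=2d_{b-1}+1$, as required.
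\end{proof}

In the next three subsections we fix a generic flag. All nearby flags are generic too.

\subsection{Thin Indices}

\begin{proof}[Proof of Lemma \ref{lem:thin}]
Put $\Lambda=\Lambda_{a-1}$. Let $g$ be a linear combination of functions $A(\cdot,W)$ with $W\in\Lambda^\perp\cap\Omega$, and suppose that $g$ vanishes on $\Lambda$. Let $E\supset\Lambda$ be any $a$-dimensional subspace close to $\Lambda_a$. By \eqref{eq:member} we have $g|_E\in\cB(\Lambda,E)$, and so $g|_E=0$ because $a$ is thin. These $E$ cover a nonempty open subset of $\Omega$. Hence $g=0$. It follows that
\[
\rho_a\ge\rk(\Lambda,\Lambda^\perp)=\rk(V,\Lambda^\perp)=\rk(\Lambda^\perp,V)=\dim\cA|_{\Lambda^\perp}\ge t_{a^*}.
\]

Now let $a\ge3$ and suppose $\rho_{a-1}\le t_{a^*}$. Let $\mathcal C$ be the span of the functions $A(\cdot,W)|_\Lambda$ with $W\in\Lambda^\perp\cap\Omega$. We have just seen that $\dim\mathcal C\ge t_{a^*}$. Let $\Gamma\subset\Lambda$ be any hyperplane close to $\Lambda_{a-2}$. The span of the $A(\cdot,W)|_\Lambda$ with $W\in\Gamma^\perp\cap\Omega$ contains $\mathcal C$ and has dimension $\rho_{a-1}$, so it equals $\mathcal C$. The spaces $\Gamma^\perp$ cover a nonempty open subset of $\Omega$. By the identity theorem, $A(\cdot,W)|_\Lambda\in\mathcal C$ for all $W\in\Omega$. Hence $\rho_{a-1}=\dim\cA|_\Lambda\ge t_{a-1}$.
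\end{proof}

\subsection{Thick Indices}

\begin{proof}[Proof of Lemma \ref{lem:thick}]
Put $E=\Lambda_a$ and write $\Lambda_{a-1}=\ker\ell_0$ with $\ell_0\in E^*$. For $\ell$ near $\ell_0$, the elements of $\cU|_E$ divisible by $\ell^2$ form a space of constant positive dimension. These spaces are the kernels of a holomorphic family of linear maps, so they have a nowhere vanishing holomorphic local section $\ell\mapsto u_\ell$. Let $j\ge2$ be the least order of vanishing of $u_\ell$ along $\ker\ell$, as $\ell$ varies. Then $u_\ell=\ell^jg_\ell$, where $g_\ell(Z)$ is holomorphic in $(\ell,Z)$.

Fix $\ell$ such that $g_\ell\not\equiv0$ on $\ker\ell$. Differentiating with respect to $\ell$ in a direction $\lambda\in E^*$ gives
\[
\ell^{j-1}\bigl(j\lambda g_\ell+\ell\,\partial_\lambda g_\ell\bigr)\in\cU|_E.
\]
Let $\lambda$ run through $a-1$ forms which are independent on $\ker\ell$. The resulting functions are independent modulo $\ell^j$. Together with $u_\ell$ they are $a$ independent elements of $\cU|_E$ vanishing on $\ker\ell$.
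\end{proof}

\subsection{Detecting Quadratic Mappings}

\begin{proof}[Proof of Lemma \ref{lem:jump}]
Put $E=\Lambda_a$, and choose $\ell_0,\lambda_0\in E^*$ with $\Lambda_{a-1}=\ker\ell_0$ and $\Lambda_{a-2}=\ker\ell_0\cap\ker\lambda_0$. For $\ell$ near $\ell_0$, the space $\cB_\ell=\cB(\ker\ell,E)$ has dimension $a$.

Fix such an $\ell$. Let $\ell'=\ell+\delta\lambda$, where $\delta\ne0$ is small and $\lambda$ is near $\lambda_0$. Then
\[
\cB_\ell|_{\ker\ell'}\subset\cB(\ker\ell\cap\ker\lambda,\ \ker\ell').
\]
The pair of subspaces on the right is close to $(\Lambda_{a-2},\Lambda_{a-1})$, so the space on the right has dimension $c_{a-1}<a$. The forms $\ell'$ fill an open set, and therefore $t_{a-1}(\cB_\ell)<a=\dim\cB_\ell$. Lemma \ref{lem:restr}(i), applied in $E$, now forces $t_2(\cB_\ell)\le2$. By Lemma \ref{lem:restr}(ii) and $\dim E=a$ we obtain
\[
\cB_\ell=\varphi_\ell E^*
\]
with $\varphi_\ell$ holomorphic on $E\cap\Omega$.

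Put $\varphi=\varphi_{\ell_0}$. Since $\ell\ell_0\varphi_\ell\in\cU|_E$, we have $\ell\varphi_\ell\in\cB_{\ell_0}$. Thus $\ell\varphi_\ell=\eta\varphi$ for some nonzero $\eta\in E^*$. For $\ell$ in a dense open set, $\varphi$ does not vanish identically on $\ker\ell$. For these $\ell$ the form $\eta$ is a multiple of $\ell$, and so $\cB_\ell=\varphi E^*$.

The map $W\mapsto E\cap W^\perp$, from $\Omega\setminus E^\perp$ to the hyperplanes of $E$, is continuous and open and takes the value $\Lambda_{a-1}$. Hence \eqref{eq:member} gives $A(\cdot,W)|_E\in\varphi E^*$ for all $W$ in a nonempty open set, and then for all $W\in\Omega$. Restricting to $\Lambda_2\subset E$, we get $t_2\le2$.
\end{proof}

\subsection{A Degree Bound}
The same count bounds the degree of those mappings of type (ii) in Theorem \ref{thm:main} which involve no free function. For spheres this bound is contained in \cite{CGYY}.

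\begin{corollary}
Let $n\ge3$ and $r\le n/2+1$. If the system \eqref{eq:system} with $K=K_f$ has rank $r-1$, then $H_f$ is rational of degree at most $(N_f-1)/(n-1)$.
\end{corollary}

\begin{proof}
By Remark \ref{rem:cramer} we may take the components of $f$ to be coprime forms of some degree $e$. On a generic projective line, \eqref{eq:system} is a matrix pencil with one-dimensional generic kernel, and $f$ is a solution without zeros. So $f$ is a solution of least degree there. The $e+1$ coefficient vectors of a solution of least degree of a pencil are independent \cite[Chapter XII, \S3]{Ga}. Hence $\deg H_f\le e+1=t_2$.

Let $2\le b\le b^*$. If $b$ or $b^*$ is thin, then \eqref{eq:sym} and Lemma \ref{lem:thin} give $c_b+c_{b^*}\ge2t_2$. If both are thick, then $c_b+c_{b^*}\ge m+1\ge2r\ge2t_2$. So \eqref{eq:sum} gives $N_f+1\ge2+(n-1)t_2$.
\end{proof}

\section{Extremal Mappings}\label{sec:ex}

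\begin{example}\label{ex:range}
Let $n\ge2$ and let $Q$ be arbitrary. Choose coordinates with $\la Z,Z\ra=x_0+\dots+x_n$, where $x_j=\pm|Z_j|^2$. Put $s=\lfloor m/2\rfloor$, $X=\sum_{j<s}x_j$ and $Y=\sum_{j\ge s}x_j$, and consider
\[
(X+Y)\bigl(x_n(X-Y)-x_0^2\bigr)=x_n(X^2-Y^2)-x_0^2(X+Y).
\]
The two summands on the right share only the monomial $x_0^2x_n$, and it cancels. The number of monomials which remain is
\[
\binom{s+1}2+\binom{m-s+1}2+m-2=\lfloor n^2/4\rfloor+2n.
\]
The corresponding monomials in $Z$ are the components of a reduced mapping to a hyperquadric, with $N=\lfloor n^2/4\rfloor+2n-1$. Its multiplier is $x_n(X-Y)-x_0^2$, which has rank $n+2$. Reduced mappings of degree at most two have rank at most $n+1$, so the degree is three.
\end{example}

\begin{example}\label{ex:k}
Let $3\le k\le(n+3)/2$ and choose $Q$ with $\nu\ge k-1$. Let $\alpha_1,\dots,\alpha_{k-1}$ be a basis of a totally isotropic subspace of $V$, and let $\beta$ be a null vector outside it. Put $u_i=\la Z,\alpha_i\ra$ and $v=\la Z,\beta\ra$. Let $T=\C^k$ with its standard form and basis $e_i$, and put
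\[
f=(vu_1,\dots,vu_{k-1},u_1^2).
\]
The components are independent and coprime, so $H_f$ has rank $k$ and degree three. The vectors
\[
\alpha_i\otimes e_j-\alpha_j\otimes e_i\quad(i<j<k),\qquad\alpha_1\otimes e_1-\beta\otimes e_k
\]
span a totally isotropic subspace $K\subset K_f$ of dimension $\binom{k-1}2+1$. The form on $K^\perp\supset K_f^\perp$ has rank $k(n+1)-2\dim K$. Hence $N_f\le k(n+4-k)-5$, and equality holds by the estimate of Section \ref{sec:rank}.
\end{example}

For even $n$ and $k=(n+4)/2$, Example \ref{ex:range} gives equality in Theorem \ref{thm:rank}(ii). Example \ref{ex:k} does so for all other $k$. This finishes the proof of Theorem \ref{thm:rank}.

\section{Proof of the Classification}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Passing to the reduced part does not increase $N$, so we assume that $H$ is reduced. If $H$ is rational of degree at most two, it is of type (i) by Proposition \ref{prop:quad}. Suppose that it is not.

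If $n=2$, then $N\le3$. After enlarging the target if necessary, Theorem \ref{thm:FLR} shows that $H$ is of type (iii). If $n\ge3$, put $k=\lfloor n/2\rfloor+2$. Then $3\le k\le(n+4)/2$ and
\[
k(n+4-k)-5=\lfloor n^2/4\rfloor+2n-1>N.
\]
By Theorem \ref{thm:rank}(ii), the rank of $H$ is at most $\lfloor n/2\rfloor+1$. Propositions \ref{prop:normal} and \ref{prop:quad} show that $H$ is of type (ii).

The degree separates type (i) from the other two. For $n=2$, a mapping of type (ii) has $r=2$. A linear relation would make $[f]$ linear, so $K_f=0$ and $N_f=5$. Hence it is not of type (iii).

The criterion for equivalence is part of Proposition \ref{prop:normal}. Finally, the mapping of Example \ref{ex:range} has rank $n+2$, so it is not of type (i) or (ii). For $n=2$ it is reduced with $N=4$, so it is not of type (iii) either.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:list}]
A mapping of degree at most two belongs to (i). Its linear relations are spanned by the $\binom r2$ relations $f_if_j-f_jf_i=0$.

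Any other mapping has rank $r\le3$. This follows from Theorem \ref{thm:rank}(ii), with $k=4$ if $n\ge4$ and with $k=3$ if $n=3$. So it is equivalent to $H_f$ with $r\in\{2,3\}$ and $[f]$ not linear. Moving the base point along $Q$, we may divide by $f_1$ whenever convenient.

Let $r=2$. A nontrivial relation $\ell_1f_1+\ell_2f_2=0$ would give $[f]=[\ell_2:-\ell_1]$. Hence $K_f=0$, which is (ii).

Let $r=3$. If $K_f=0$, we are in (v). If $\dim K_f=1$, we order the components so that the relation $\sum\ell_if_i=0$ has $\ell_3\ne0$. With $\varphi=f_2/f_1$ we obtain (iv).

Suppose that there are two relations $\lambda,\lambda'\in(V^*)^3$ which are independent over $\C$. The entries of $\lambda$ are not all proportional, since the $f_i$ are independent. So they are coprime. If $\lambda\times\lambda'$ vanished identically, $\lambda'$ would be a polynomial multiple of $\lambda$, hence a constant multiple, which is excluded. Therefore $[f]=[\lambda\times\lambda']$. The three quadratic forms are coprime because $[f]$ is not linear. This is (iii).

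Conversely, let $f=\lambda\times\lambda'$ have coprime components. Any linear relation is of the form $\lambda''=g\lambda+g'\lambda'$ with rational functions $g,g'$. Then $gf=\lambda''\times\lambda'$ and $g'f=\lambda\times\lambda''$ are triples of quadratic forms, so $g$ and $g'$ are constant. Thus the linear relations form a space of dimension two. In particular the components of $f$ are independent, since a constant relation would give $n+1$ independent linear ones.

The values of $N$ follow from \eqref{eq:N}. The invariants $r$ and $\dim K_f$ distinguish the five families.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Since $2n-1\le4n-6$, Theorem \ref{thm:list} shows that the mapping is equivalent to some $H_B$. The rank $r$ of $B$ is at least two.

\emph{Rank two.} After a similarity of $T$, its form is $|\cdot|^2+\varepsilon|\cdot|^2$ and $f=(\la Z,\alpha\ra,\la Z,\beta\ra)$. The space $K_f$ is spanned by $\beta\otimes e_1-\varepsilon\alpha\otimes e_2$. By \eqref{eq:N} we have $N=2n-1$ if this vector is null, and $N=2n$ otherwise. This gives the condition in (a).

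Let $G$ be the Gram matrix of $\alpha,\beta$. By Proposition \ref{prop:normal} and Witt's theorem, two such mappings are equivalent if and only if they have the same $\varepsilon$ and $\widetilde G=c\,CGC^*$. Here $C$ is a similarity of $T$ and $c$ is the factor of a similarity of $V$. Negative $c$ occur exactly when $\mu=\nu$.

For $\varepsilon=1$ the matrix $G$ is traceless, so it can be brought to $0$ or to $\operatorname{diag}(1,-1)$. For $\varepsilon=-1$ we have $G=\left(\begin{smallmatrix}x&\zeta\\ \bar\zeta&x\end{smallmatrix}\right)$ with $x$ real. The group $SU(1,1)$ acts on these matrices as the identity component of the Lorentz group of $x^2-|\zeta|^2$. Up to positive factors there are six orbits, represented by
\[
0,\qquad\pm\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad\pm\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
They have different signatures, so they stay distinct under all $C$ and all $c>0$.

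A plane of signature $(i_+,i_-)$ and nullity $i_0$ exists in $V$ if and only if $i_++i_0\le\mu$ and $i_-+i_0\le\nu$. If $\nu=1$, this leaves one case with $\varepsilon=1$ and three with $\varepsilon=-1$. If $\nu\ge2$, all eight cases occur. If moreover $\mu=\nu$, the two pairs marked $\pm$ are identified and six classes remain.

\emph{Rank at least three.} Theorem \ref{thm:rank}(i) with $k=3$ gives $3n-4\le N\le2n-1$. Hence $n=3$, $N=5$ and $\dim\ker B^{(2)}=4$. Let $V_\lambda$ denote the generalized eigenspaces of $B$. The kernel of $B^{(2)}$ is the sum of its kernels on $\operatorname{Sym}^2V_0$ and on the spaces $V_\lambda\otimes V_{-\lambda}$, one for each pair $\pm\lambda\ne0$.

Since $r\ge3$, the space $V_0$ is zero or a single Jordan block. If $\dim V_0=j$, it contributes $\lceil j/2\rceil$ to the kernel, by the Clebsch--Gordan formula. The other spaces contribute at most $\lfloor(4-j)^2/4\rfloor$ in total. The sum can be four only if $j=0$ and $V=V_\lambda\oplus V_{-\lambda}$ with two-dimensional summands, and $B^{(2)}$ vanishes on $V_\lambda\otimes V_{-\lambda}$. The last condition says that $B$ is diagonalizable. The spectrum of $B$ is invariant under conjugation, so after a real scaling $\lambda\in\{1,i\}$. Conversely, every such $B$ gives $N=5$.

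For $\lambda=1$ the eigenspaces are orthogonal nondegenerate planes. By Proposition \ref{prop:quad}, the class of $H_B$ corresponds to the unordered pair of their signatures. This pair is $\{(2,0),(1,1)\}$ if $\nu=1$, and it is $\{(2,0),(0,2)\}$ or $\{(1,1),(1,1)\}$ if $\nu=2$. For $\lambda=i$ the eigenspaces are complementary totally isotropic planes. Such a pair exists only if $\nu=2$, and it is then unique up to isometry. This gives the stated numbers of classes.
\end{proof}

\end{document}
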